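\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Spd}{Spd}

\title{On the weighted cohomology of $p$-adic period spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

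\begin{document}
\maketitle

\begin{abstract}
We construct an analogue of the weighted cohomology of Goresky--Harder--MacPherson for basic $p$-adic period spaces and local shtuka spaces, attached to any extended pure inner form of a quasi-split group. It satisfies Poincar\'e duality and takes tempered representations to tempered representations. For this cohomology, the Kottwitz formula of Hansen--Kaletha--Weinstein holds at every discrete parameter without an error term. We also prove that the inner cohomology with coefficients in a square-integrable representation is square-integrable.
\end{abstract}

\section{Introduction}\label{sec:intro}
The cohomology of a non-compact locally symmetric space is studied by means of estimates over Siegel domains. They lead to Langlands' criterion, which detects square-integrability by the exponents of constant terms, and to the fact that the inner cohomology comes from the discrete spectrum. By imposing bounds on the same exponents one obtains the weighted cohomology of \cite{GHM}, whose two middle versions are dual to each other. This paper establishes $p$-adic counterparts of these results.

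Let $F$ be a $p$-adic field and $(G,b,\mu)$ a local Shimura datum over $F$ with $b$ basic. Via the Hodge--Tate period map, the local Shimura variety at infinite level is a $J_b(F)$-torsor over the admissible locus $\mathcal{F}^a$ of the dual datum. A smooth representation $\rho$ of $J_b(F)$ over $\overline{\Q}_\ell\cong\C$ therefore gives a $G(F)$-equivariant sheaf $\mathcal{L}_\rho$ on $\mathcal{F}^a$. For irreducible $\rho$ we put
\[
 H^i_c(\rho)=H_c^{i+d}(\mathcal{F}^a_{\C_p},\mathcal{L}_\rho),\qquad H^i(\rho)=H_c^{-i}(\rho^\vee)^\vee,\qquad d=\dim\mathcal{F}^a.
\]
These are representations of $G(F)$ of finite length, and $H^i(\rho)$ is the cohomology without supports. The image of the natural map $H^i_c(\rho)\to H^i(\rho)$ is called the inner cohomology. With the Hecke operators of Fargues--Scholze \cite{FS}, these definitions extend to non-minuscule $\mu$.

The Kottwitz conjecture describes this cohomology when $\rho$ has a supercuspidal parameter. For a general discrete parameter $\phi$ and $\rho\in\Pi_\phi(J_b)$, Hansen--Kaletha--Weinstein \cite[Theorem 1.0.2]{HKW} proved, assuming the refined local Langlands correspondence, that
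\begin{equation}\label{eq:HKW}
 \sum_i(-1)^i[H^i(\rho)]=\sum_{\pi\in\Pi_\phi(G)}\dim\Hom_{S_\phi}(\delta_{\pi,\rho},r_\mu)\,[\pi]+\mathrm{err},
\end{equation}
where the character of $\mathrm{err}$ vanishes on the regular elliptic set. Here $r_\mu$ is the representation of $\widehat G$ of highest weight $\mu$, and $\delta_{\pi,\rho}$ is the representation of the centralizer $S_\phi$ which measures the relative position of $\pi$ and $\rho$.

The error term does occur. For the Drinfeld upper half plane and $\rho=\mathbf{1}$, we have $H_c^0(\rho)=\St$ and $H_c^1(\rho)=\mathbf{1}$. This cohomology is neither self-dual nor tempered, and its Euler characteristic is $[\St]-[\mathbf{1}]$, whereas the main term of \eqref{eq:HKW} is $2[\St]$.

These defects come from the boundary of $\mathcal{F}^a$, which one would like to control by reduction theory. Mieda \cite{Mie26} studied $p$-adic Siegel domains with the aim of extending the duality theorems of \cite{Far06,Mie14}. He proved, as conjectured in \cite{CFS}, that $\mathcal{F}^a$ has a Siegel domain if and only if it is the whole weakly admissible locus. This happens only for a short list of data. We show that duality and square-integrability nevertheless hold in general.

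We assume that $G$ is an extended pure inner form of a quasi-split group, that is, the Frobenius-centralizer of a basic element of such a group. This covers all quasi-split groups and all groups with connected center, in particular all adjoint groups.

\begin{thm}[{Theorem \ref{thm:main}}]\label{thm:intro}
Let $b\in B(G,\mu)$ be basic, with $\mu$ not necessarily minuscule, and let $\rho$ be an irreducible tempered representation of $J_b(F)$. There is a canonical factorization
\[
 H_c^i(\rho)\longrightarrow W^-H^i(\rho)\longrightarrow W^+H^i(\rho)\longrightarrow H^i(\rho)
\]
through representations of $G(F)$ of finite length with the following properties.
\begin{enumerate}
 \item We have $W^-H^i(\rho)^\vee\cong W^+H^{-i}(\rho^\vee)$.
 \item The representations $W^\pm H^i(\rho)$ are tempered.
 \item If $\rho$ is square-integrable, then the image $H^i_{(2)}(\rho)$ of the middle arrow is a direct sum of square-integrable representations, and $H^i_{(2)}(\rho)^\vee\cong H^{-i}_{(2)}(\rho^\vee)$.
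 \item If $\rho$ is square-integrable, then under the assumption of \eqref{eq:HKW} we have
 \[
  \sum_i(-1)^i[W^\pm H^i(\rho)]=\sum_{\pi\in\Pi_\phi(G)}\dim\Hom_{S_\phi}(\delta_{\pi,\rho},r_\mu)\,[\pi].
 \]
\end{enumerate}
\end{thm}

Parts (i)--(iii) use no form of the local Langlands correspondence, and Theorem \ref{thm:main} contains an unconditional version of (iv). Since the inner cohomology is a subquotient of the image of the middle arrow, we obtain a statement about the usual cohomology.

\begin{cor}
If $\rho$ is tempered, then its inner cohomology is tempered in every degree. If $\rho$ is square-integrable, then its inner cohomology is a direct sum of square-integrable representations.
\end{cor}

Let us explain the proof. The boundary of $\mathcal{F}^a$ is governed by the non-basic strata of the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve. The groups $H_c^i(\rho)$ and $H^i(\rho)$ arise by applying a Hecke operator to the $!$-extension and the $*$-extension of $\rho$ from its basic stratum. We insert two extensions $W^\pm(\rho)$ between these. They are defined by truncating, on each stratum, the exponents of a single central cocharacter, namely the slope of that stratum.

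The main step is to show that this one condition per stratum bounds the exponents of all geometric constant terms in all directions. To treat a direction $\lambda$, we rotate it towards the slope or its negative. When a wall is crossed, the constant term changes from the stalk to the costalk of a sheaf on $\Bun_M$, for the Levi subgroup $M$ of the wall. The difference between the two comes from more stable $M$-bundles, and so it is controlled by induction. These bounds are preserved by Hecke operators, and on a basic stratum they become Casselman's criterion. This gives (ii).

For square-integrable $\rho$, the same argument shows that the exponent zero occurs only on components of negative degree for $W^-(\rho)$, and only on components of positive degree for $W^+(\rho)$. This separation gives (iii). For (iv) we combine it with a Hermitian symmetry, which comes from Scholze's motivic theory \cite{Sch}.

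Truncation by exponents is the idea of Goresky--Harder--MacPherson \cite{GHM}; see also \cite{Mor} and, for unstable strata in geometric invariant theory, \cite{HL}. We depend on the finiteness and second adjointness theorems of Hamann--Hansen--Scholze \cite{HHS}. That discrete series should extend to distinguished sheaves on $\Bun_G$ is part of Fargues' conjecture \cite{Far16}; see \cite{HM} for the present state of the categorical conjecture.

We expect more to be true for square-integrable $\rho$: the two weighted cohomologies should coincide, be concentrated in degree $0$, and realize $\phi$ with its monodromy. We prove the first of these statements under a condition on Fargues--Scholze parameters, which holds for inner forms of $\GL_n$ (Proposition \ref{prop:equal}). The other two are not proved here. The Weil group of the reflex field acts on all the groups above by functoriality, but we make no assertion about this action.

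Section \ref{sec:extension} collects the facts on $\Bun_G$ that we use and defines $W^\pm(\rho)$. Section \ref{sec:wall} contains the wall-crossing argument. We prove (ii) and (iii) in Section \ref{sec:hecke}, and (iv) in Section \ref{sec:kottwitz}.

\medbreak
\noindent{\bfseries Notation}\quad
Let $F$ be a finite extension of $\Q_p$, with uniformizer $\varpi$, normalized valuation $v_F$ and residue field $k_F$. We fix a prime $\ell\neq p$ and an isomorphism of $\Lambda=\overline{\Q}_\ell$ with $\C$. It defines absolute values, complex conjugation and positive square roots in $\Lambda$. All representations are smooth and defined over $\Lambda$.

For a reductive $p$-adic group $J$, we write $D^f(J)$ for the category of complexes of representations whose total cohomology has finite length, and $K(J)$ for its Grothendieck group. Irreducible tempered and square-integrable representations have unitary central character. A representation of finite length is called tempered if its irreducible subquotients are.

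We use the six-functor formalism $D(-)$ of \cite{HHS}. It is the base change of the motivic formalism of \cite{Sch} along the $\ell$-adic realization, and on $\Bun_G$ it agrees with $D_{\mathrm{lis}}(-,\Lambda)$ of \cite{FS}. Tate twists are trivialized.

\section{Weighted extensions}\label{sec:extension}
If $G$ is the Frobenius-centralizer of a basic element of $G^*$, then $\Bun_G\cong\Bun_{G^*}$ compatibly with Hecke operators \cite[Corollary III.4.3]{FS}. We may therefore assume from now on that $G$ is quasi-split, provided that we work with two arbitrary basic elements of $B(G)$.

\subsection{Strata and constant terms}
Fix a maximal split torus $S$ of $G$. Let $\fa\subset X_*(S)\otimes\Q$ be the span of the cocharacters with values in the derived group, and choose a Weyl-invariant inner product $(-,-)$ on $\fa$. For $\lambda\in\fa$, let $P_\lambda$ be the parabolic subgroup defined by the roots $\alpha$ with $\langle\alpha,\lambda\rangle\ge0$, and let $M_\lambda$ be the centralizer of $\lambda$.

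Let $M=M_\lambda$; the case $\lambda=0$ is that of $G$. The points of $\Bun_M$ are the elements $c\in B(M)$. We write $J^M_c$ for the Frobenius-centralizer of $c$, and omit $M$ when $M=G$. The slopes of the bundle attached to $c$ are given by the negative of its Newton cocharacter. This is $M$-conjugate to an element of $X_*(S)\otimes\Q$, whose projection $s\in\fa$ along the center of $G$ we call a \emph{slope} of $c$. It is unique up to the Weyl group of $M$.

Put $L=M\cap M_s$. By \cite[\S 6]{Kot}, $c$ is the image of a basic element $c_L\in B(L)$ of slope $s$, and $J^M_c=J^L_{c_L}$. We set
\[
 \lVert c\rVert=(s,s)^{1/2},\qquad \deg_\lambda(c)=(\lambda,s).
\]
The function $\deg_\lambda$ is locally constant on $\Bun_M$, because $(\lambda,-)$ is a rational multiple of a character of $M$. We write $c'<c$ if $c'$ is a generization of $c$ other than $c$.

\begin{lem}\label{lem:norm}
The numbers $\lVert c\rVert$, for all $M$ and $c$, form a closed discrete subset of $\R$. For each $c$ there are only finitely many $c'<c$, and they satisfy $\lVert c'\rVert<\lVert c\rVert$.
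\end{lem}

\begin{proof}
Newton points have bounded denominators, and an element of $B(M)$ is determined by its Newton point and its Kottwitz invariant. If $c'<c$, then by \cite[Theorems III.2.3, III.2.7]{FS} the Kottwitz invariants agree, and a slope of $c'$ lies in the convex hull of the Weyl orbit of $s$ without belonging to that orbit. The assertions follow.
\end{proof}

Consider the diagram $\Bun_G\xleftarrow{p}\Bun_{P_\lambda}\xrightarrow{q}\Bun_{M_\lambda}$. The map $q$ is cohomologically smooth. By a theorem of Hamann--Imai we have $q^!\cong q^*(-\otimes\mathcal{I}_\lambda^{\otimes2})$, where $\mathcal{I}_\lambda$ is the local system given by the square root of the modulus character of $P_\lambda$, shifted by the dimension of $q$; see \cite[\S 2.1]{HHS}. The normalized constant term is
\[
 \CT_\lambda(A)=q_!p^*A\otimes\mathcal{I}_\lambda.
\]
The second adjointness theorem \cite[Theorem 1.2.1 (3)]{HHS} states that
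\begin{equation}\label{eq:second}
 \CT_{-\lambda}(A)\cong q_*p^!A\otimes\mathcal{I}_\lambda^{-1}.
\end{equation}
We write $\CT^M_\eta$ for the constant term on $\Bun_M$ along $M\cap P_\eta$.

Sheaves on the stratum of $c\in B(G)$ are complexes of representations of $J_c(F)$. Let $s$ be a slope of $c$. Throughout the paper, $i_c^*$ and $i_c^!$ denote the stalk and the costalk \emph{tensored with the restriction of $\mathcal{I}_s^{-1}$ to $c_{M_s}$}. The right adjoint of $i_c^*$ is written $i_{c*}$, and the left adjoint of $i_c^!$ is written $i_{c!}$. For basic $c$ there is no twist. The same conventions apply to $\Bun_M$.

\begin{prop}\label{prop:CT}
The following hold for $G$, and likewise for every $M_\xi$ in place of $G$.
\begin{enumerate}
 \item For $\lambda,\eta\in\fa$ and small rational $\delta>0$, we have $\CT^{M_\lambda}_\eta\circ\CT_\lambda\cong\CT_{\lambda+\delta\eta}$.
 \item Suppose that $c\in B(M_\lambda)$ has basic image $b\in B(G)$. Then $i_c^*\CT_\lambda(A)$ is the normalized Jacquet module $r_\lambda(i_b^*A)$ along the parabolic subgroup of $J_b$ defined by $\lambda$. Up to central cocharacters of $G$, every $F$-rational cocharacter of $J_b$ arises from such a pair $(\lambda,c)$.
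 \item Let $c\in B(G)$ have slope $s$, and put $L=M_s$. Then
 \[
  i_{c_L}^*\CT_s\cong i_c^*,\qquad i_{c_L}^*\CT_{-s}\cong i_c^!.
 \]
\end{enumerate}
\end{prop}

\begin{proof}
(i) This follows from base change and the multiplicativity of modulus characters.

(ii) Over $c$, the stack $\Bun_{P_\lambda}$ is the classifying stack of the parabolic subgroup of $J_b(F)$ in question. The resulting functor is left adjoint to normalized induction. For the last assertion, use that $G$ is quasi-split to conjugate a given cocharacter of $J_b$ into $X_*(S)$. The corresponding Frobenius-conjugate of $b$ centralizes it.

(iii) The unipotent radical of $P_s$ has positive slopes. Hence, over $c_L$, the map $p$ identifies $\Bun_{P_s}$ with the stratum of $c$ \cite[\S III.5]{FS}, and $q^*$ is an equivalence. Then $q^!$ is an equivalence as well, so that $q_*q^*\cong\mathrm{id}$ and $q_!q^*\cong-\otimes\mathcal{I}_s^{-2}$. The first formula now follows from the definition of $\CT_s$, and the second from \eqref{eq:second}.
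\end{proof}

Let $T_\mu(A)=h_{2!}(h_1^*A\otimes\mathcal{S}_\mu)$ be the Hecke operator attached to a cocharacter $\mu$. Here $h_1,h_2\colon\Hck_G\to\Bun_G$ are the two projections, and $\mathcal{S}_\mu$ is the Satake sheaf. As in \cite[\S IX.2]{FS} and \cite{Sch}, we place the modification at a fixed geometric point $\Spd\C_p$ and regard $T_\mu$ as an endofunctor of $D(\Bun_G)$. The passage from $\Bun_G\times\Spd\C_p$ back to $\Bun_G$ concerns only the second factor, so it commutes with stalks and constant terms; we suppress it. Since the center of $G(F)$ acts trivially on $\mathcal{S}_\mu$, the functor $T_\mu$ commutes with the natural action of this center on sheaves.

Let $D^f(\Bun_G)$ be the category of sheaves all of whose stalks have finite length. We impose no condition on the support.

\begin{prop}\label{prop:finite}
The functors $i_{c!}$, $i_{c*}$, $i_c^!$, $\CT_\lambda$, $T_\mu$ and Verdier duality $\DD$ preserve the categories $D^f$. Each stalk of $\CT_\lambda(A)$ or $T_\mu(A)$ depends only on the restriction of $A$ to a quasi-compact open substack. On $D^f$, the functor $\DD$ is an involution which commutes with $T_\mu$, and $i_c^!\DD A\cong(i_c^*A)^\vee$.
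\end{prop}

\begin{proof}
The slopes of a filtered bundle are bounded in terms of its graded pieces, and the modifications of bounded type of a given bundle form a quasi-compact space. This proves the second assertion, and reduces the first to sheaves with finitely many non-zero stalks.

Such a sheaf lies in $D^f$ if and only if it is compact and universally locally acyclic. Indeed, a representation has finite length if and only if it is finitely generated and admissible. Now apply \cite[Theorems 1.2.1, 1.3.1]{HHS} and \cite[Theorem IX.2.2]{FS}. The same theorems give the assertions on $\DD$, as $\mathcal{S}_\mu$ is self-dual.
\end{proof}

\subsection{Exponents}
Let $X\in D^f(J)$, and let $\lambda$ be a rational multiple of a central cocharacter of the group underlying $J$. Choose $N>0$ with $N\lambda$ integral, and put $z=(N\lambda)(\varpi)$. The \emph{$\lambda$-exponents} of $X$ are the numbers $N^{-1}\log\lvert a\rvert$, where $a$ runs through the eigenvalues of $z$ on the cohomology of $X$. The complex $X$ decomposes functorially into summands with a single exponent, and there are no morphisms, in any degree, between complexes without a common exponent. We write $X_0$ for the summand with exponent $0$.

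We use Casselman's criterion in the following form \cite[\S III.1, \S III.2]{Wal}. Let $\pi$ be a representation of finite length with a unitary central character. Then $\pi$ is tempered if and only if, for every non-zero $F$-rational cocharacter $\lambda$ of the derived group, all $\lambda$-exponents of $r_\lambda(\pi)$ are $\le0$. It is a direct sum of irreducible square-integrable representations if and only if all these exponents are $<0$.

\begin{defn}
A sheaf $A\in D^f(\Bun_G)$ is \emph{tempered} if, for all $\lambda\in\fa\smallsetminus\{0\}$ and $c\in B(M_\lambda)$, the $\lambda$-exponents of $i_c^*\CT_\lambda(A)$ are $\le0$.
\end{defn}

\begin{lem}\label{lem:hom}
Let $A,A'\in D^f(\Bun_G)$. Suppose that for every non-basic $c$, of slope $s$, the complexes $i_c^*A$ and $i_c^!A'$ have no $s$-exponent in common. Then restriction gives an isomorphism
\[
 \RHom(A,A')\cong\prod_{b\ \mathrm{basic}}\RHom(i_b^*A,i_b^*A').
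\]
\end{lem}

\begin{proof}
We work on one connected component, and number its points $c_0,c_1,\ldots$ so that $\lVert c_n\rVert$ is non-decreasing. By Lemma \ref{lem:norm}, the set $U_n=\{c_0,\ldots,c_n\}$ is open, and $c_n$ is closed in it. The point $c_0$ is the basic one. For $n\ge1$, the fiber of $\RHom_{U_n}(A,A')\to\RHom_{U_{n-1}}(A,A')$ is $\RHom(i_{c_n}^*A,i_{c_n}^!A')=0$. It remains to pass to the limit over $n$.
\end{proof}

\begin{prop}\label{prop:W}
Let $b\in B(G)$ be basic and $\rho$ an irreducible representation of $J_b(F)$. There are unique extensions $W^\pm(\rho)\in D^f(\Bun_G)$ of $\rho$, supported on the connected component of $b$, whose $s$-exponents at every non-basic $c$ of slope $s$ are as follows:
\[
 \begin{array}{c|cc}
  & i_c^* & i_c^!\\ \hline
  W^-(\rho) & <0 & \ge0\\
  W^+(\rho) & \le0 & >0
 \end{array}
\]
The identity of $\rho$ extends uniquely to morphisms
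\[
 i_{b!}\rho\to W^-(\rho)\to W^+(\rho)\to i_{b*}\rho.
\]
We have $\End(W^\pm(\rho))=\Lambda$ and $\DD W^\pm(\rho)\cong W^\mp(\rho^\vee)$.
\end{prop}

\begin{proof}
Let $U_n$ be as in the preceding proof, and suppose that $A=W^-(\rho)$ has been constructed on $U_{n-1}$. Let $j\colon U_{n-1}\to U_n$ be the inclusion, put $c=c_n$, and write $i_c^*j_*A=X_{<0}\oplus X_{\ge0}$ according to the $s$-exponents. The fiber of $j_*A\to i_{c*}X_{\ge0}$ extends $A$ to $U_n$. Its stalk at $c$ is $X_{<0}$, and its costalk is $X_{\ge0}[-1]$. This constructs $W^-(\rho)$. For $W^+(\rho)$ we use $X_{>0}$ in place of $X_{\ge0}$.

Uniqueness, the morphisms and the endomorphism rings are given by Lemma \ref{lem:hom}. Finally, $\DD$ exchanges stalks with costalks and reverses the signs of exponents, so it exchanges the two rows of the table.
\end{proof}

In particular, the center of $G(F)$ acts on $W^\pm(\rho)$, and hence on $T_\mu W^\pm(\rho)$, through the central character of $\rho$.

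\subsection{The main theorem}
Fix basic elements $b,b'\in B(G)$ and a cocharacter $\mu$. For an irreducible representation $\rho$ of $J_b(F)$, we apply $H^i(i_{b'}^*T_\mu(-))$ to the morphisms of Proposition \ref{prop:W}. This defines representations of $J_{b'}(F)$ of finite length and maps
\[
 H_c^i(\rho)\to W^-H^i(\rho)\to W^+H^i(\rho)\to H^i(\rho).
\]
All of them vanish for almost all $i$. We index the Hecke operators so that $H^*(\rho)$ is the cohomology in \eqref{eq:HKW} for the group $J_{b'}$; see \cite[\S 6.4]{HKW}. Let $H^i_{(2)}(\rho)$ be the image of the middle arrow.

For a tempered representation, the weak Jacquet module along a parabolic subgroup is the part of the normalized Jacquet module with unitary central exponents. A virtual tempered representation is \emph{supertempered} if its weak Jacquet modules along all proper parabolic subgroups vanish in the Grothendieck group. Square-integrable representations are supertempered. By a theorem of Herb \cite{Herb}, a supertempered virtual representation whose character vanishes on the regular elliptic set is zero.

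\begin{thm}\label{thm:main}
Let $\rho$ be an irreducible tempered representation of $J_b(F)$.
\begin{enumerate}
 \item We have $W^-H^i(\rho)^\vee\cong W^+H^{-i}(\rho^\vee)$ and $H^i_{(2)}(\rho)^\vee\cong H^{-i}_{(2)}(\rho^\vee)$.
 \item The sheaves $T_\mu W^\pm(\rho)$ and the representations $W^\pm H^i(\rho)$ are tempered.
 \item If $\rho$ is square-integrable, then $H^i_{(2)}(\rho)$ is a direct sum of square-integrable representations.
 \item If $\rho$ is square-integrable, then, for either sign, $\sum_i(-1)^i[W^\pm H^i(\rho)]$ is the unique supertempered virtual representation whose character agrees with that of $\sum_i(-1)^i[H^i(\rho)]$ on the regular elliptic set.
\end{enumerate}
\end{thm}

The main term of \eqref{eq:HKW} is a sum of square-integrable representations, so Theorem \ref{thm:main} implies Theorem \ref{thm:intro}. Part (i) follows from Propositions \ref{prop:finite} and \ref{prop:W}; note that by uniqueness, $\DD$ takes the map $W^-(\rho)\to W^+(\rho)$ to the corresponding map for $\rho^\vee$.

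\section{Wall-crossing}\label{sec:wall}
The definition of $W^\pm(\rho)$ involves only the directions $\pm s$ at a point of slope $s$. We now bound the exponents in all directions. We order $\R^2$ lexicographically.

\begin{thm}\label{thm:wall}
Let $\rho$ be an irreducible tempered representation of $J_b(F)$, and let $\varepsilon\in\{\pm1\}$. Let $\lambda\in\fa\smallsetminus\{0\}$ and $c\in B(M_\lambda)$. Every $\lambda$-exponent $x$ of $i_c^*\CT_\lambda W^\varepsilon(\rho)$ satisfies
\[
 \bigl(x,-\varepsilon\deg_\lambda(c)\bigr)\le(0,0).
\]
If $\rho$ is square-integrable, the inequality is strict.
\end{thm}

\begin{proof}
Put $A=W^\varepsilon(\rho)$. Let $\Omega=\{v\in\R^2\mid v\ge0\}$ if $\rho$ is square-integrable, and $\Omega=\{v\in\R^2\mid v>0\}$ otherwise. We have to show that $(x,-\varepsilon\deg_\lambda(c))\notin\Omega$. The set $\Omega$ is stable under addition and under multiplication by positive numbers, and it contains $v$ or $-v$ for each $v\neq0$.

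We argue by induction on $\lVert c\rVert$, for all $\lambda$ simultaneously. This is possible by Lemma \ref{lem:norm}. Let $s$ be a slope of $c$.

\emph{Case 1: $s=0$.} The image of $c$ in $B(G)$ is basic. By Proposition \ref{prop:CT} (ii), $i_c^*\CT_\lambda(A)$ is either zero or $r_\lambda(\rho)$, and Casselman's criterion applies.

\emph{Case 2: $s\neq0$ and $\lambda\in\Q s$.} We may assume that $\lambda=\pm s$. Let $\bar c\in B(G)$ be the image of $c$. By Proposition \ref{prop:CT} (iii), $i_c^*\CT_\lambda(A)$ is $i_{\bar c}^*A$ for $\lambda=s$, and $i_{\bar c}^!A$ for $\lambda=-s$. Proposition \ref{prop:W} gives the following possibilities.
\begin{itemize}
 \item If $\lambda=-\varepsilon s$, then $x<0$.
 \item If $\lambda=\varepsilon s$, then $x\le0$ and $-\varepsilon\deg_\lambda(c)=-(s,s)<0$.
\end{itemize}
Thus the strict inequality holds. No induction hypothesis was used in this case.

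\emph{Case 3: $\lambda$ and $s$ span a plane $\Pi\subset\fa$.} Let $L=M_\lambda\cap M_s$ be the centralizer of $\Pi$, and let $c_L\in B(L)$ be the basic element of slope $s$ above $c$. For $\xi\in\Pi\smallsetminus\{0\}$, let $c_\xi$ be the image of $c_L$ in $B(M_\xi)$. It has slope $s$, so $\lVert c_\xi\rVert=\lVert c\rVert$ and $\deg_\xi(c_\xi)=(\xi,s)$.

For a basis $(\xi,\eta)$ of $\Pi$ and small $\delta>0$, put
\[
 H(\xi,\eta)=i_{c_L}^*\CT_{\xi+\delta\eta}(A)\in D^f(J^L_{c_L}(F)).
\]
If $\xi\notin\Q s$, then $M_\xi\cap M_s=L$. Proposition \ref{prop:CT} (i), together with Proposition \ref{prop:CT} (iii) for $M_\xi$, therefore gives
\begin{equation}\label{eq:wall}
 H(\xi,s)\cong i_{c_\xi}^*\CT_\xi(A),\qquad H(\xi,-s)\cong i_{c_\xi}^!\CT_\xi(A).
\end{equation}
All elements of $\Pi$ are central in $L$. Hence $H(\xi,\eta)=\bigoplus_eH(\xi,\eta)_e$, where $e$ runs through the linear forms $\Pi\to\R$, and the only $\zeta$-exponent of $H(\xi,\eta)_e$ is $e(\zeta)$ for each $\zeta\in\Pi$.

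Suppose that $(x,-\varepsilon\deg_\lambda(c))\in\Omega$. By \eqref{eq:wall} there is a form $e$ with $e(\lambda)=x$ and $H(\lambda,s)_e\neq0$. Consider the linear map
\[
 v\colon\Pi\to\R^2,\qquad v(\xi)=\bigl(e(\xi),-\varepsilon(\xi,s)\bigr).
\]
We have $v(\lambda)\in\Omega$ and $v(s)\neq0$. Choose $s'\in\{s,-s\}$ with $v(s')\in\Omega$, and put $\xi_t=\lambda+ts'$. Then $v(\xi_t)\in\Omega$ for all rational $t\ge0$. We claim that
\begin{equation}\label{eq:cross}
 H(\xi_t,-s)_e\cong H(\xi_t,s)_e\qquad\text{for all rational $t\ge0$.}
\end{equation}

To see this, write $\xi=\xi_t$ and $B=\CT_\xi(A)$. Let $j\colon U\to\Bun_{M_\xi}$ be the open substack consisting of the finitely many points $c'<c_\xi$. Such a point has $\lVert c'\rVert<\lVert c\rVert$ and $\deg_\xi(c')=(\xi,s)$. Since $v(\xi)\in\Omega$, the induction hypothesis shows that $e(\xi)$ is not a $\xi$-exponent of $i_{c'}^*B$.

Let $z=(N\xi)(\varpi)$, which acts naturally on all sheaves on $\Bun_{M_\xi}$. The twists in our normalization of stalks on $\Bun_{M_\xi}$ are trivial on $z$. Filtering $j^*B$ by strata, we find a polynomial $f$ such that $f(z)$ kills $j^*B$, and such that no root $a$ of $f$ satisfies $N^{-1}\log\lvert a\rvert=e(\xi)$. Then $f(z)$ kills the third term of the exact triangle
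\[
 i_{c_\xi}^!B\to i_{c_\xi}^*B\to i_{c_\xi}^*j_*j^*B.
\]
So the $e$-part of that term vanishes, and \eqref{eq:cross} follows from \eqref{eq:wall}.

As $t$ varies, the parabolic subgroup $P_{\xi_t}$ changes at only finitely many rational values of $t$. The two sides of \eqref{eq:cross} correspond to the parabolic subgroups on the two sides of $t$. For large $t$ we have $P_{\xi_t}=P_{s'+\delta\lambda}$. Applying \eqref{eq:cross} at $t=0$ and at each positive value where the parabolic changes, we obtain
\[
 H(s',\lambda)_e\cong H(\lambda,s)_e\neq0.
\]
The element $c_{s'}$ is basic in $M_{s'}$. By Proposition \ref{prop:CT} (i) and (ii), $H(s',\lambda)$ is a Jacquet module of $i_{c_{s'}}^*\CT_{s'}(A)$. Hence $e(s')$ is an $s'$-exponent of the latter complex. As $v(s')\in\Omega$, this contradicts Case 2.
\end{proof}

The theorem characterizes $W^\pm(\rho)$ without reference to slopes.

\begin{cor}\label{cor:adjoint}
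For tempered $\rho$, the sheaves $W^\pm(\rho)$ are tempered. For every tempered sheaf $A$ we have
\begin{align*}
 \RHom(W^-(\rho),A)&\cong\RHom(\rho,i_b^*A),\\
 \RHom(A,W^+(\rho))&\cong\RHom(i_b^*A,\rho).
\end{align*}
\end{cor}

\begin{proof}
The first assertion is contained in Theorem \ref{thm:wall}. By Proposition \ref{prop:CT} (iii), the $s$-exponents of a tempered sheaf are $\le0$ on stalks and $\ge0$ on costalks. Now apply Lemma \ref{lem:hom}.
\end{proof}

\begin{cor}\label{cor:unitary}
Let $\rho$ be tempered, and let $c\in B(G)$ be non-basic of slope $s$. Every irreducible subquotient $\tau$ of the cohomology of $(i_c^!W^-(\rho))_0$ is tempered, and in particular unitary.
\end{cor}

\begin{proof}
Let $\eta\in\fa$, and let $c'\in B(M_s\cap M_\eta)$ map to $c_{M_s}$. Put $\xi=-s+\delta\eta$ with $\delta>0$ small. By Proposition \ref{prop:CT}, $r_\eta(\tau)$ is a subquotient of the cohomology of $i_{c'}^*\CT_\xi W^-(\rho)$. The $s$-exponent of $\tau$ is zero, so an $\eta$-exponent $y$ of $r_\eta(\tau)$ gives the $\xi$-exponent $\delta y$. Therefore $y\le0$.

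Apply this to $\eta$ and $-\eta$ with $\eta$ central in $M_s$, and recall that the center of $G(F)$ acts on $\tau$ by a unitary character. It follows that the central character of $\tau$ is unitary. Casselman's criterion now shows that $\tau$ is tempered.
\end{proof}

\section{Temperedness and square-integrability}\label{sec:hecke}
We need a weak form of the compatibility between constant terms and Hecke operators. The method is standard; see \cite{BG}, \cite[\S IX.7]{FS} and \cite{Ham}. A full treatment is announced in \cite{HHS}. We give a proof because the order of the filtration matters to us.

\begin{prop}\label{prop:hecke}
Let $\lambda\in\fa\smallsetminus\{0\}$, $M=M_\lambda$ and $c\in B(M)$. There are elements $c_1,\ldots,c_r\in B(M)$ with $\deg_\lambda(c_1)\le\cdots\le\deg_\lambda(c_r)$, and exact functors
\[
 \Phi_n\colon D^f(J^M_{c_n}(F))\to D^f(J^M_c(F))
\]
commuting with the action of the center of $M(F)$, with the following property. For $A\in D^f(\Bun_G)$ there is a functorial filtration
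\[
 0=F_0(A)\to F_1(A)\to\cdots\to F_r(A)=i_c^*\CT_\lambda T_\mu(A)
\]
whose $n$-th graded piece is $\Phi_n(i_{c_n}^*\CT_\lambda(A))$.
\end{prop}

\begin{proof}
Put $P=P_\lambda$, and let $Y$ be the support of $\mathcal{S}_\mu$ in $\Hck_G\times_{h_2,\Bun_G}\Bun_P$. It classifies bounded modifications $\mathcal{E}_1\dashrightarrow\mathcal{E}_2$ with a $P$-reduction of $\mathcal{E}_2$. By base change, $q_!p^*T_\mu(A)$ is the $!$-pushforward of $h_1^*A\otimes\mathcal{S}_\mu$ along $Y\to\Bun_P\to\Bun_M$.

At each geometric point of $Y$, the reduction of $\mathcal{E}_2$ induces a reduction of $\mathcal{E}_1$. Let $k$ be $\deg_\lambda$ of the $M$-bundle obtained from $\mathcal{E}_1$, minus $\deg_\lambda$ of the $M$-bundle obtained from $\mathcal{E}_2$. By \cite[Proposition VI.3.1]{FS}, the function $k$ defines a finite stratification of $Y$, whose stratum $Y_k$ is the corresponding part of $\Hck_P$.

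The loci $\{k\ge k_0\}$ are closed. Indeed, a positive multiple of $(\lambda,-)$ is the highest weight of a representation $V$ of $G$ whose highest weight line is stable under $P$. Up to a positive factor, $\deg_\lambda$ is the degree of the resulting line subbundle of $V(\mathcal{E}_i)$. The line subbundle of $V(\mathcal{E}_1)$ is the saturation of the one coming from $V(\mathcal{E}_2)$. So $k$ is an increasing function of an order of vanishing at the point of modification, which is upper semicontinuous. By excision we obtain a filtration of $q_!p^*T_\mu(A)$ by the contributions of the $Y_k$, in which smaller values of $k$ come first.

To compute these contributions, consider the map
\[
 g\colon\Hck_P\to\Bun_P\times_{q,\Bun_M,h_1}\Hck_M
\]
which retains the first $P$-bundle and the modification of $M$-bundles. It is a base change of $L^+P\backslash\Gr_P\to L^+P\backslash\Gr_M$. The kernel of $L^+P\to L^+M$ is pro-unipotent and acts trivially on $\Gr_M$. Hence, by the compatibility of the Satake category with constant terms \cite[Proposition VI.7.13]{FS}, the $!$-pushforward along $g$ of $\mathcal{S}_\mu|_{Y_k}$ is the pullback of a finite sum $\mathcal{S}_k$ of shifted Satake sheaves on $\Hck_M$. By the projection formula and base change, the contribution of $Y_k$ to $\CT_\lambda T_\mu(A)$ is $\Psi_k(\CT_\lambda(A))$, where
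\[
 \Psi_k(B)=\mathcal{I}_\lambda\otimes h_{2!}\bigl(h_1^*(B\otimes\mathcal{I}_\lambda^{-1})\otimes\mathcal{S}_k\bigr).
\]

The functor $\Psi_k$ preserves $D^f(\Bun_M)$. It commutes with the action of the center of $M(F)$, because the Hecke operators for $M$ do and the two modulus characters cancel. The stalk $i_c^*\Psi_k(B)$ involves only finitely many strata $c'$, and these satisfy $\deg_\lambda(c')=\deg_\lambda(c)+k$. Filtering $B$ by these strata, we obtain the required filtration, with functors of the form $i_c^*\Psi_ki_{c'!}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
The functors $\Phi_n$ create no new $\lambda$-exponents. Hence $T_\mu$ preserves tempered sheaves, and $T_\mu W^\pm(\rho)$ is tempered by Corollary \ref{cor:adjoint}.

The representation $W^\pm H^i(\rho)$ has the same central character as $\rho$. Jacquet functors are exact, so Proposition \ref{prop:CT} (ii) shows that it satisfies Casselman's criterion for temperedness.
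\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
Let $\lambda\neq0$, and let $c\in B(M_\lambda)$ map to $b'$. Since $\rho$ is square-integrable, Theorem \ref{thm:wall} gives, for all $c'\in B(M_\lambda)$,
\begin{equation}\label{eq:separate}
 \begin{aligned}
 (i_{c'}^*\CT_\lambda W^-(\rho))_0&=0&&\text{if $\deg_\lambda(c')\ge0$,}\\
 (i_{c'}^*\CT_\lambda W^+(\rho))_0&=0&&\text{if $\deg_\lambda(c')\le0$.}
 \end{aligned}
\end{equation}
In Proposition \ref{prop:hecke}, let $m$ be the number of indices $n$ with $\deg_\lambda(c_n)<0$. By the first line of \eqref{eq:separate}, the map $F_m(W^-(\rho))_0\to F_r(W^-(\rho))_0$ is an isomorphism. By the second line, $F_m(W^+(\rho))_0=0$. The filtration is functorial, so the map
\[
 F_r(W^-(\rho))_0\to F_r(W^+(\rho))_0
\]
is zero.

On the $i$-th cohomology, this is the map $r_\lambda(W^-H^i(\rho))_0\to r_\lambda(W^+H^i(\rho))_0$. By exactness its image is $r_\lambda(H^i_{(2)}(\rho))_0$. Together with (ii), this shows that all $\lambda$-exponents of $r_\lambda(H^i_{(2)}(\rho))$ are negative. We conclude by Casselman's criterion.
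\end{proof}

The two extensions coincide under a condition on the semisimple parameters of \cite[\S IX.4]{FS}.

\begin{prop}\label{prop:equal}
Let $\rho$ be square-integrable. Suppose that no sheaf $i_{c!}\tau$, with $c$ non-basic and $\tau$ irreducible tempered, has the same Fargues--Scholze parameter as $\rho$. Then $W^-(\rho)\cong W^+(\rho)$, so that $W^\pm H^i(\rho)=H^i_{(2)}(\rho)$.

For $G=\GL_n$ the hypothesis always holds, and every $H^i_{(2)}(\rho)$ is a direct sum of copies of the Jacquet--Langlands transfer of $\rho$ to $J_{b'}(F)$.
\end{prop}

\begin{proof}
As $\End(W^-(\rho))=\Lambda$, the excursion operators act on $W^-(\rho)$ through the parameter of $\rho$. The same is then true of $i_{c!}\tau$ for every irreducible subquotient $\tau$ of the cohomology of $i_c^!W^-(\rho)$. By Corollary \ref{cor:unitary} and the hypothesis, we have $(i_c^!W^-(\rho))_0=0$ for all non-basic $c$. Hence $W^-(\rho)$ satisfies the conditions which define $W^+(\rho)$.

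With our normalization, the parameter of $i_{c!}\tau$ is that of $\tau$ composed with the standard embedding of $L$-groups \cite[Theorem IX.7.2]{FS}. For inner forms of general linear groups, the Fargues--Scholze parameter is the semisimplification of the usual one \cite[Theorem 1.0.3]{HKW}. A tempered parameter of $\GL_n$ is determined by its semisimplification. That of $\rho$ is indecomposable, and that of $i_{c!}\tau$ is not, so the hypothesis holds. Finally, the summands of $H^i_{(2)}(\rho)$ are square-integrable and have the same parameter as $\rho$.
\end{proof}

\section{The Kottwitz formula}\label{sec:kottwitz}
In this section we prove Theorem \ref{thm:main} (iv).

\subsection{Comparison of the two extensions}
We first show that $W^-(\rho)$ and $W^+(\rho)$ always agree in Grothendieck groups. For $c'<c$ in $B(G)$, let $\gamma_{c,c'}\colon K(J_{c'}(F))\to K(J_c(F))$ be the map induced by $i_c^*i_{c'*}$. Complex conjugation is not continuous on $\overline{\Q}_\ell$, so the next lemma needs an argument.

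\begin{lem}\label{lem:conj}
The map $\gamma_{c,c'}$ commutes with complex conjugation of representations.
\end{lem}

\begin{proof}
Our normalizing characters are real, so we may ignore them. Let $\mathcal{T}=D_{\mathrm{mot}}(\overline{k}_F)\otimes\C$ be the category of motives over $\overline{k}_F$ with complex coefficients, as in \cite{Sch}. Its compact objects are dualizable, and the endomorphism ring of its unit is $\C$. It has a $\C$-linear tensor functor to $D(\Lambda)$, given by the $\ell$-adic realization. It also has an antilinear tensor autoequivalence, given by conjugating the coefficients.

By \cite[Theorem 3.1]{Sch}, motivic sheaves on the stratum of $c$ are smooth representations of $J_c(F)$ with coefficients in $\mathcal{T}$, and $i_{c'}^*$ preserves compact objects. Its right adjoint $i_{c'*}$ is therefore $\mathcal{T}$-linear and preserves colimits. It follows that $i_c^*i_{c'*}$ commutes with both realization and conjugation.

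Let $\tau$ be a complex representation of $J_{c'}(F)$ of finite length. Regard it as having coefficients in $\mathcal{T}$, and put $Y(\tau)=i_c^*i_{c'*}\tau$. We have $i_{c'*}\tau=\DD i_{c'!}\tau^\vee$. So, by part (v) of the same theorem, $Y(\tau)^K$ is dualizable for every open pro-$p$ subgroup $K$ of $J_c(F)$.

A rational-valued element $f$ of the Hecke algebra of level $K$ thus has a trace on $Y(\tau)^K$, which is a complex number. Tensor functors preserve traces. Realization shows that this number is the trace of $f$ on $\gamma_{c,c'}[\tau]$. Conjugation shows that it is replaced by its conjugate when $\tau$ is. The lemma follows from the linear independence of characters.
\end{proof}

\begin{prop}\label{prop:classes}
If $\rho$ is tempered, then $[i_c^*W^-(\rho)]=[i_c^*W^+(\rho)]$ for every $c\in B(G)$.
\end{prop}

\begin{proof}
We may assume that $c$ lies in the component of $b$. For any $A\in D^f(\Bun_G)$, excision shows that the classes $u_c=[i_c^*A]$ and $v_c=[i_c^!A]$ satisfy
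\begin{equation}\label{eq:recursion}
 u_c-v_c=\sum_{c'<c}\gamma_{c,c'}(v_{c'}).
\end{equation}
Let $(u_c^\pm,v_c^\pm)$ be these classes for $W^\pm(\rho)$. They are determined inductively by \eqref{eq:recursion}, the initial values $u_b^\pm=v_b^\pm=[\rho]$, and the conditions on exponents in Proposition \ref{prop:W}.

Write $h$ for the conjugate of the contragredient. By duality, the classes attached to $W^+(\rho^\vee)$ are $((v_c^-)^\vee,(u_c^-)^\vee)$. By Lemma \ref{lem:conj}, their conjugates $(hv_c^-,hu_c^-)$ also satisfy \eqref{eq:recursion}. Conjugation does not change exponents, and $h\rho\cong\rho$ because $\rho$ is unitary. Therefore
\begin{equation}\label{eq:hermitian}
 u_c^+=hv_c^-.
\end{equation}

We prove by induction that $u_c^+=u_c^-$ and $v_c^+=v_c^-$. Let $c$ be non-basic, and assume this for all $c'<c$. Then \eqref{eq:recursion} gives $u_c^+-v_c^+=u_c^--v_c^-$; call this class $w$. Taking the part with $s$-exponent zero, we get
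\[
 w_0=(u_c^+)_0=-(v_c^-)_0.
\]
By Corollary \ref{cor:unitary}, $(v_c^-)_0$ is a combination of unitary representations, so it is fixed by $h$. Hence \eqref{eq:hermitian} gives $(u_c^+)_0=(v_c^-)_0$, and $w_0=0$. It follows that, for both signs, $u_c^\pm$ is the part of $w$ with negative exponents and $-v_c^\pm$ is the part with positive exponents.
\end{proof}

\begin{cor}\label{cor:super}
If $\rho$ is square-integrable, then $\sum_i(-1)^i[W^\pm H^i(\rho)]$ is supertempered.
\end{cor}

\begin{proof}
Let $\lambda\neq0$ and $c'\in B(M_\lambda)$. By Proposition \ref{prop:finite} and excision, the class of $i_{c'}^*\CT_\lambda(A)$ depends only on the classes of the stalks of $A$. By Proposition \ref{prop:classes}, it is the same for $A=W^-(\rho)$ and $A=W^+(\rho)$. One of the two lines of \eqref{eq:separate} applies to $c'$, so the part of this class with exponent zero vanishes.

Proposition \ref{prop:hecke} now gives $[i_c^*\CT_\lambda T_\mu W^\pm(\rho)]_0=0$ for every $c\in B(M_\lambda)$. Take $c$ above $b'$. The weak Jacquet module is contained in the part with $\lambda$-exponent zero, so the claim follows from Proposition \ref{prop:CT} (ii) and Theorem \ref{thm:main} (ii).
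\end{proof}

\subsection{Elliptic characters}
The following lemma is a weak form of the Harris--Viehmann conjecture, and is familiar in connection with \cite{HKW}. We include a proof for completeness.

\begin{lem}\label{lem:nonelliptic}
Let $c\in B(G)$ be non-basic, and let $\tau$ be an irreducible representation of $J_c(F)$. The character of $i_{b'}^*T_\mu i_{c!}\tau$ vanishes on the regular elliptic set of $J_{b'}(F)$.
\end{lem}

\begin{proof}
Let $s$ be a slope of $c$. Let $\theta$ be the character of $J_c$ given by the determinant on the Lie algebra of the unipotent radical of $P_s$. It is trivial on the center of $G$, and $\langle\theta,s\rangle\neq0$. Put $R=\Lambda[t^{\pm1}]$, and let $g\in J_c(F)$ act on $\widetilde\tau=\tau\otimes R$ by $\tau(g)t^{v_F(\theta(g))}$. Then $\widetilde\tau$ is admissible over $R$, and it is finitely generated as a representation over $\Lambda$.

Put $X=i_{b'}^*T_\mu i_{c!}\widetilde\tau$. We apply \cite[Theorem IX.2.2]{FS} with the two coefficient rings $\Lambda$ and $R$. It shows that $X$ is compact as a complex of representations over $\Lambda$, and that its invariants under any open pro-$p$ subgroup are perfect over $R$. For $a\in\Lambda^\times$, let $X_a$ be the cone of $t-a$ on $X$. The complex in the lemma is $X_1$. All the $X_a$ have finite length, have the same central character, and lie in a fixed finite set of Bernstein components.

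By \cite[Proposition 3.1]{BDK}, only finitely many cuspidal supports in these components carry an irreducible representation which has this central character and whose character is non-zero on the regular elliptic set. Let $\Sigma$ be the finite set of all irreducible representations with one of these cuspidal supports.

For $\pi\in\Sigma$, the complex $\RHom(X,\pi)$ is finite-dimensional, because $X$ is compact. So $t-a$ acts invertibly on it for almost all $a$. For almost all $a$ we thus have $\RHom(X_a,\pi)=0$ for every $\pi\in\Sigma$. Then the summand of $X_a$ with these cuspidal supports vanishes, since otherwise its top cohomology would have a quotient in $\Sigma$.

Let $f$ be a test function supported on the regular elliptic set. We have shown that the trace of $f$ on $X_a$ is zero for almost all $a$. This trace is a Laurent polynomial in $a$, so it is also zero for $a=1$.
\end{proof}

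\begin{proof}[Proof of Theorem \ref{thm:main} (iv)]
The cone of $W^\pm(\rho)\to i_{b*}\rho$ lies in $D^f(\Bun_G)$ and vanishes on the basic strata. By Proposition \ref{prop:finite} and excision, the difference
\[
 \sum_i(-1)^i[H^i(\rho)]-\sum_i(-1)^i[W^\pm H^i(\rho)]
\]
is a finite combination of classes $[i_{b'}^*T_\mu i_{c!}\tau]$ with $c$ non-basic and $\tau$ irreducible. Its character vanishes on the regular elliptic set by Lemma \ref{lem:nonelliptic}. The second sum is supertempered by Corollary \ref{cor:super}, and the uniqueness is Herb's theorem.
\end{proof}

\begin{thebibliography}{Mie26}
\bibitem[BDK]{BDK} J.~Bernstein, P.~Deligne and D.~Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. \textbf{47} (1986), 180--192.
\bibitem[BG]{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002), 287--384.
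\bibitem[CFS]{CFS} M.~Chen, L.~Fargues and X.~Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. \textbf{9} (2021), 213--267.
\bibitem[Far06]{Far06} L.~Fargues, \emph{Dualit\'e de Poincar\'e et involution de Zelevinsky dans la cohomologie \'equivariante des espaces rigides}, preprint, 2006.
\bibitem[Far16]{Far16} L.~Fargues, \emph{Geometrization of the local Langlands correspondence: an overview}, arXiv:1602.00999.
\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GHM]{GHM} M.~Goresky, G.~Harder and R.~MacPherson, \emph{Weighted cohomology}, Invent. Math. \textbf{116} (1994), 139--213.
\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015), 871--912.
\bibitem[Ham]{Ham} L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.
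\bibitem[HHS]{HHS} L.~Hamann, D.~Hansen and P.~Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem[HKW]{HKW} D.~Hansen, T.~Kaletha and J.~Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi \textbf{10} (2022), e13.
\bibitem[HM]{HM} D.~Hansen and L.~Mann, \emph{The categorical local Langlands conjecture}, arXiv:2606.00983.
\bibitem[Her]{Herb} R.~A.~Herb, \emph{Supertempered virtual characters}, Compositio Math. \textbf{93} (1994), 139--154.
\bibitem[Kot]{Kot} R.~E.~Kottwitz, \emph{Isocrystals with additional structure}, Compositio Math. \textbf{56} (1985), 201--220.
\bibitem[Mie14]{Mie14} Y.~Mieda, \emph{Zelevinsky involution and $\ell$-adic cohomology of the Rapoport--Zink tower}, preprint, 2014.
\bibitem[Mie26]{Mie26} Y.~Mieda, \emph{On Siegel domains in $p$-adic period spaces}, arXiv:2611.40359.
\bibitem[Mor]{Mor} S.~Morel, \emph{Complexes pond\'er\'es sur les compactifications de Baily--Borel: le cas des vari\'et\'es de Siegel}, J. Amer. Math. Soc. \textbf{21} (2008), 23--61.
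\bibitem[Sch]{Sch} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem[Wal]{Wal} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.
\end{thebibliography}

\end{document}
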